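\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[left=3cm, right=3cm, bottom=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title{Area bounds for the thresholding scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interfaces produced by the Merriman--Bence--Osher thresholding scheme in $\R^2$ and $\R^3$ have area bounded independently of the time step and of the number of steps, provided the initial boundary has bounded density ratios. The bound holds through all singularities. It implies that the energy convergence assumed by Laux and Otto is equivalent to convergence of the actual areas. In every dimension, we show that a single step multiplies the perimeter by at most a constant, which cannot be taken to be one.
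\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\R^d$, $d\geq2$, be a set of finite measure and finite perimeter $P(E)$, and let
\[
G_h(x)=(2\pi h)^{-d/2}e^{-|x|^2/2h}.
\]
The thresholding scheme of Merriman, Bence and Osher \cite{MBO} with time step $h>0$ is defined by
\[
T_hA:=\{G_h*\one_A>1/2\},\qquad E^0_h:=E,\qquad E_h^{n}:=T_hE_h^{n-1}.
\]
It is a standard algorithm for mean curvature flow. Its convergence to the level set flow was proved by Evans \cite{Evans} and by Barles and Georgelin \cite{BG}.

Mean curvature flow decreases area, and the minimizing movements scheme of \cite{ATW,LS} does so by construction. For thresholding, Esedo\u{g}lu and Otto \cite{EO} found a substitute. The nonlocal energy
\[
P_h(A):=\sqrt{\frac{\pi}{2h}}\iint G_h(z)\,|\one_A(x+z)-\one_A(x)|\dd x\dd z
\]
satisfies $P_h(A)\leq P(A)$ and $P_h(T_hA)\leq P_h(A)$, so that
\begin{equation}\label{eq:energy}
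P_h(E^n_h)\leq P(E).
\end{equation}
The variational theory of the scheme \cite{LO1,LO2,FL} rests on this estimate. However, $P_h$ does not see oscillations below the scale $\sqrt h$, and \eqref{eq:energy} gives no bound for the area of $\partial E^n_h$. The coarea formula controls the area of $\{G_h*\one_A=\lambda\}$ only on average in $\lambda$, while the scheme always selects $\lambda=1/2$.

This leaves the question whether the discrete interfaces have bounded area as $h\to0$. Swartz and Yip \cite[Proposition 1]{SY} proved that they do as long as the limiting flow is smooth. To our knowledge, no such bound has been proved beyond the first singularity.\footnote{In the summary \cite[Theorem 1.1]{FL} the a priori bound is written with the perimeter of the discrete sets. The estimate proved in the papers summarized there is \eqref{eq:energy}. The perimeter itself can increase; see Section \ref{sec:sharp}.} We answer the question in dimensions two and three. For $R\geq0$, set
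\[
\Theta(R):=1+\sup_{x\in\R^d,\ r>R}\frac{P(E;B(x,r))}{r^{d-1}}.
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There is an absolute constant $C$ such that, for all $h>0$ and $n\geq1$,
\begin{equation}\label{eq:global}
\Hd(\partial E^n_h)\leq C\,\Theta(\sqrt{nh})\,P(E),
\end{equation}
and, for every ball $B(x,r)$,
\begin{equation}\label{eq:local}
\Hd(\partial E^n_h\cap B(x,r))\leq C\,\Theta(\sqrt{nh})^2\,r^{d-1}.
\end{equation}
\end{theorem}

Here $\partial$ is the topological boundary, so the same bounds hold for the perimeter. If $\Theta(0)<\infty$, as for a bounded Lipschitz domain, they are uniform in $h$ and $n$. For an arbitrary set of finite perimeter we have $\Theta(R)\leq1+R^{1-d}P(E)$, and the bounds are uniform once the time $nh$ stays away from zero.

The proof has three steps. The function $u=G_h*\one_{E_h^{n-1}}$ is entire, so an estimate of Donnelly and Fefferman \cite{DF} controls the area of $\{u=1/2\}$, except where $u$ stays close to $1/2$ on a ball much larger than $\sqrt h$. Such a ball carries energy proportional to its volume. The second step excludes this by bounding the density ratios of the energy, through a discrete version of Huisken's monotonicity formula \cite{Huisken}. As in Ilmanen's work on the Allen--Cahn equation \cite{Ilmanen}, the difficulty is the sign of a discrepancy term. We reduce it to an inequality for subadditive functions on the half-line, and only there do we use $d\leq3$. The third step is a covering argument.

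Laux and Otto \cite{LO1,LO2} proved that limits of the scheme are weak solutions of mean curvature flow under an assumption of energy convergence. Write $E_h(t):=E_h^{\lceil t/h\rceil}$, and suppose that $h_j\to0$ and $\one_{E_{h_j}(t)}\to\one_{E(t)}$ in $L^1(\R^d\times(0,t_0))$. Their assumption is
\begin{equation}\label{eq:LO}
\int_0^{t_0}P_{h_j}(E_{h_j}(t))\dd t\longrightarrow\int_0^{t_0}P(E(t))\dd t.
\end{equation}
It is modeled on the assumption of Luckhaus and Sturzenhecker \cite{LS}, which concerns true areas. Theorem \ref{thm:main} allows us to identify the two.

\begin{corollary}\label{cor:conv}
Let $d\in\{2,3\}$ and $\Theta(0)<\infty$. Then \eqref{eq:LO} holds if and only if
\begin{equation}\label{eq:LS}
\int_0^{t_0}\Hd(\partial E_{h_j}(t))\dd t\longrightarrow\int_0^{t_0}P(E(t))\dd t.
\end{equation}
\end{corollary}

Fuchs and Laux \cite[Theorem 1.2]{FL} proved \eqref{eq:LO} when $E$ is a finite intersection of bounded, strictly mean convex sets of class $C^{2,\alpha}$. For such data, therefore, the areas converge through the singularities. In the last section we treat a single step in any dimension, with no assumption on density ratios (Theorem \ref{thm:one}).

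\subsection{Notation}
We write $B(x,r)$ for open balls, $|D\one_A|$ for the perimeter measure of $A$, and $f^\pm$ for the positive and negative parts of $f$. We write $X\lesssim Y$ if $X\leq CY$, where $C$ depends only on $d$ and, in Section \ref{sec:one}, on the level $\lambda$. Standard facts on sets of finite perimeter can be found in \cite{Maggi}.

\section{Preliminaries}

Our first lemma is the nodal estimate of \cite{DF}, adapted to Gaussian convolutions. We include its short proof.

\begin{lemma}[after Donnelly--Fefferman \cite{DF}]\label{lem:nodal}
Let $f:\R^d\to[-1,1]$ be measurable, $v=G_1*f$ and $k\geq1$. Suppose that $|v(y)|\geq e^{-k^2}$ for some $y$ with $|y-x|\leq k$. Then, for all $r>0$,
\[
\Hd(\{v=0\}\cap B(x,r))\lesssim\max(k,r)^2\,r^{d-1}.
\]
\end{lemma}

\begin{proof}
The function $v$ is entire and $|v(\xi+i\eta)|\leq e^{|\eta|^2/2}$. Let $M(r)$ be the maximum of $|v|$ on the polydisc with center $x$ and radius $r$. Then $M(r)\leq e^{dr^2/2}$, and $M(r)\geq e^{-k^2}$ for $r\geq k$. Since $\log M$ is convex in $\log r$, the quantity $N(r)=\log(M(4r)/M(r))$ is nondecreasing. Hence
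\[
N(r)\leq(8d+1)\max(k,r)^2 .
\]
Put $H(\zeta)=v(x+r\zeta)/M(4r)$. Then $|H|\leq1$ on the polydisc of radius $4$, and $|H(\zeta^0)|=e^{-N(r)}$ at some point $\zeta^0$ of the closed unit polydisc.

If $g$ is holomorphic with $|g|\leq1$ on the disc of radius $4$, and $|a|\leq1$, then
\[
\#\{t\in[-1,1]:g(t)=0\}+\int_{-1}^1\log\frac1{|g(t)|}\dd t\lesssim\log\frac1{|g(a)|}.
\]
To see this, factor $g$ into a Blaschke product and a function without zeros, and use Harnack's inequality. Apply the bound for the integral successively in the variables $\zeta_2,\dots,\zeta_d$, and then the bound for the number of zeros in $\zeta_1$. We get
\[
\int_{[-1,1]^{d-1}}\#\{t\in[-1,1]:H(t,x')=0\}\dd x'\lesssim N(r),
\]
and likewise in the other coordinate directions. The real zero set of $H$ lies in countably many smooth hypersurfaces. By the area formula, its measure in $[-1,1]^d$ is at most the sum of these $d$ integrals.
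\end{proof}

The second lemma gives the sign of the discrepancy.

\begin{lemma}\label{lem:sub}
Let $\nu(r)=r^2(4-r^2)e^{-r^2/2}$. If $\phi:(0,\infty)\to[0,\infty)$ is bounded, continuous and subadditive, then
\[
\int_0^\infty\nu(r)\phi(r)\dd r\geq0 .
\]
\end{lemma}

\begin{proof}
Since $\phi(2r)\leq2\phi(r)$, the ratio $\phi(r)/r$ attains its infimum over $(0,2]$ at some $\ell\in[1,2]$. Put $\psi(r)=\phi(r)-r\phi(\ell)/\ell$. Then $\psi$ is subadditive,
\[
\psi\geq0\ \text{ on }(0,2],\qquad\text{and}\qquad\psi(r+\ell)\leq\psi(r)\ \text{ for all }r>0.
\]
As $r\nu(r)=(r^4e^{-r^2/2})'$, it suffices to prove $\int\nu\psi\geq0$.

We group the points of $(0,\infty)$ into classes modulo $\ell$. Let $\tilde\nu$ be a function which is nonnegative on $(0,2]$ and equals $\nu$ on $(2,\infty)$, where it is negative. Denote by $S(y)$ and $S_\psi(y)$ the sums of $\tilde\nu$ and of $\tilde\nu\psi$ over the class of $y$. If $y$ is the last point of its class in $(0,2]$, or the first one in $(2,\infty)$, then the monotonicity of $\psi$ along the class gives
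\begin{equation}\label{eq:class}
S_\psi(y)\geq S(y)\psi(y).
\end{equation}
In particular $S_\psi\geq0$ on every class where $S\geq0$. Also, $\int\tilde\nu\psi$ is the integral of $S_\psi$ over any interval of length $\ell$.

We need some values of $\nu$ and of $w:=-\nu$. The only positive critical points are a maximum of $\nu$ at $1.082\ldots$ and a maximum of $w$ at $2.613\ldots$, where $w<0.636$. Moreover $\sum_{j\geq5}w(j)<0.002$, and
\[
\begin{array}{c|cccccccc}
r&0.5&0.6&0.8&1.4&1.6&1.7&1.85&1.9\\ \hline
\nu(r)\geq&0.82&1.09&1.56&1.5&1.02&0.75&0.357&0.23
\end{array}
\]
\[
\begin{array}{c|cccccccccc}
r&2.25&2.5&3&3.2&3.25&3.5&3.75&4&4.25&4.5\\ \hline
w(r)\leq&0.428&0.618&0.5&0.382&0.353&0.222&0.126&0.065&0.031&0.014
\end{array}
\]
Distinguish whether the first point of a class beyond $2$ lies in $(2,2.25]$, in $(2.25,2.5]$ or in $(2.5,\infty)$. The tables then show that
\begin{equation}\label{eq:load}
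\text{the negative terms of $S$ have total size at most $1.01$, and at most $0.75$ if $\ell\geq1.5$.}
\end{equation}

\emph{Case 1: $\ell\leq1.65$.} We take $\tilde\nu=\nu$ and show that $S(y)\geq0$ for $y\in(0.6,0.6+\ell]$. If $y\leq1.6$, then $\nu(y)\geq1.02$ and \eqref{eq:load} applies.

Let $y>1.6$ and $\kappa=16e^{-2}=2.165\ldots$. We have $\nu(y)\geq\kappa(2-y)$, because $y^2(2+y)e^{-y^2/2}$ decreases on $[1.6,\infty)$. We also have $\nu(x)\geq\kappa x-0.32$ on $[0,0.6]$; the minimum of $\nu(x)-\kappa x$ there is $-0.3137\ldots$, attained near $x=0.316$. Hence $y$ and $y-\ell$ together contribute at least $\kappa(2-\ell)-0.32$ to $S(y)$, also when $y-\ell\leq0$ and that term is absent. The later points of the class satisfy $y+j\ell>1.6+j\ell$, and we conclude from the following table.
\[
\begin{array}{c|c|c}
\ell&\kappa(2-\ell)-0.32\ \geq&\sum_{j\geq1}w(y+j\ell)\ \leq\\ \hline
{[1,1.4]}&0.979&0.636+0.222+0.014+0.002\\
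{[1.4,1.6]}&0.546&0.5+0.031+0.002\\
{[1.6,1.65]}&0.437&0.382+0.014+0.002
\end{array}
\]

\emph{Case 2: $\ell>1.65$.} We take $\tilde\nu=\nu-p$, where
\[
p=\tfrac14\one_{[0.6,1.6]}+\tfrac12\one_{[0.8,1.4]},
\]
and consider $y\in(0.5,0.5+\ell]$. We have $\tilde\nu\geq0.75$ on $[0.5,1.7]$, so $S\geq0$ there by \eqref{eq:load}. On $(1.7,1.85]$ we have $S\geq0.357-0.353-0.002$, and on $(1.85,1.9]$ we have $S\geq0.23-0.222-0.002$.

The remaining $y$ lie in $(1.9,2.5]$. They satisfy \eqref{eq:class} and $y-2\leq y-\ell\leq0.5$. Therefore, with $g(x)=w(2+x)-\nu(x)$,
\[
\int_{1.9}^{0.5+\ell}S^-\leq\int_0^{0.5}g^++\int_{3.5}^\infty w .
\]
The last integral is at most $(r^3-r)e^{-r^2/2}$ at $r=3.5$, which is less than $0.087$. Since $\nu''(r)=(8-32r^2+13r^4-r^6)e^{-r^2/2}$, the function $g$ is concave on $[0,0.5]$. It satisfies
\[
g(0)=0,\qquad g(0.1)=0.1596\ldots,\qquad g(0.3)=0.1481\ldots,\qquad g(0.4)=0.0019\ldots.
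\]
The midpoint rule gives $\int_0^{0.5}g^+\leq0.2(0.16+0.149)+0.1\cdot0.002=0.062$. Thus $\int S^-\leq0.15$.

Finally, let $y\in[1.9,2.5]$ and integrate $\psi(y)\leq\psi(a)+\psi(y-a)$ over $a\in I\cap(y-I)$. This interval has length at least $0.7$ for $I=[0.6,1.6]$, and at least $0.3$ for $I=[0.8,1.4]$. It follows that $0.325\,\psi(y)\leq2\int p\psi$. By \eqref{eq:class},
\[
\int\nu\psi=\int p\psi+\int\tilde\nu\psi\geq\Big(1-\frac{2\cdot0.15}{0.325}\Big)\int p\psi\geq0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By scaling we may take $h=1$, and we write $E^n=E^n_1$.

\subsection{Localized energies}
For a measurable set $A$ and $a,b>0$, let
\[
F_x(A;a,b):=\iint G_a(m-x)\,G_b(z)\,J(m,z)\dd m\dd z,\qquad J(m,z):=|\one_A(m+\tfrac z2)-\one_A(m-\tfrac z2)|.
\]
This is the probability that $A$ separates two random points whose midpoint and difference are independent Gaussians of variances $a$ and $b$. We put $F=\sup_xF_x$, as in the definition of entropy in \cite{CM}.

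By the semigroup property, $F$ is nonincreasing in $a$. Writing $z$ as a sum of two independent Gaussians and using the triangle inequality, we get $F_x(A;a,2b)\leq2F_x(A;a+b/4,b)$. Since $G_{b'}\lesssim G_{8b}$ for $b\leq b'\leq8b$, it follows that
\begin{equation}\label{eq:compare}
F(A;a',b')\lesssim F(A;a,b)\qquad\text{if }a'\geq a\text{ and }b\leq b'\leq8b.
\end{equation}
Integrating $D\one_A$ along segments, we also have
\begin{equation}\label{eq:initial}
F(A;a,b)\lesssim\sqrt b\,\sup_x\,G_a*|D\one_A|(x).
\end{equation}

The triangle inequality was used in \cite{EO} to compare the energies at scales with an integer ratio. We need a comparison of nearby scales, with the exact exponent $1/2$.

\begin{lemma}\label{lem:disc}
Let $d\in\{2,3\}$, $a\geq1$ and $0<b\leq2$. Then
\[
2b\,\partial_bF_x(A;a,b)-F_x(A;a,b)\leq Ca^{-1/2}F(A;a,b).
\]
\end{lemma}

\begin{proof}
Replacing a planar set $A$ by $A\times\R$ does not change these quantities, so we may assume $d=3$. We may also assume $x=0$. Differentiating $G_b$, we find
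\begin{equation}\label{eq:disc}
F_0-2b\,\partial_bF_0=\iint G_a(m)\Big(4-\frac{|z|^2}b\Big)G_b(z)J(m,z)\dd m\dd z.
\end{equation}
Let $\omega(m,z)$ be the minimum of $G_a$ on the segment with endpoints $m\pm z/2$. For a unit vector $e$, set
\[
\phi_e(r)=\int\omega(m,re)J(m,re)\dd m.
\]
This function is bounded and continuous. It is also subadditive: when a segment is cut in two, $J$ obeys the triangle inequality, and the minimum of $G_a$ on each piece is at least the minimum on the whole. Apply Lemma \ref{lem:sub} to $\phi_e(\sqrt b\,\cdot)$ and integrate in $e$. This shows that the right side of \eqref{eq:disc} becomes nonnegative when $G_a(m)$ is replaced by $\omega(m,z)$.

To estimate the error, note that
\[
0\leq G_a(m)-\omega(m,z)\leq G_a(m)\,\frac{|m||z|+|z|^2}{a}.
\]
The polynomial factors can be absorbed by doubling both variances. The error is thus at most $Ca^{-1/2}F_0(A;2a,2b)$, and \eqref{eq:compare} concludes the proof.
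\end{proof}

\subsection{Density ratios of the energy}

\begin{lemma}\label{lem:density}
Let $d\in\{2,3\}$, $n\geq1$ and $u=G_1*\one_{E^{n-1}}$. For all $x\in\R^d$ and $R\geq1/2$,
\[
\int_{B(x,R)}u(1-u)\lesssim\Theta(\sqrt n)\,R^{d-1}.
\]
\end{lemma}

\begin{proof}
For $\tau\geq1$, put
\[
\rho_\tau=\sqrt{\frac\tau{\tau+1}},\qquad a_\tau=\frac{\tau(1+\rho_\tau)}2,\qquad b_\tau=2\tau(1-\rho_\tau).
\]
Then $\tau/2\leq a_\tau\leq\tau$ and $1/2\leq b_\tau\leq1$. Define
\[
\Phi(A;\tau):=\sqrt{\tau/b_\tau}\;F(A;a_\tau,b_\tau).
\]
We claim that
\begin{equation}\label{eq:huisken}
\Phi(T_1A;\tau)\leq(1+C\tau^{-3/2})\,\Phi(A;\tau+1).
\end{equation}

Fix $x$ and write $\rho=\rho_\tau$. Let $Ug(y)=\int g(\rho y+\sqrt{1-\rho^2}\,z)G_1(z)\dd z$ be the Ornstein--Uhlenbeck operator, which is self-adjoint and positive semidefinite on $L^2(G_1\dd y)$. Set
\[
f(y)=2\one_{T_1A}(x+\sqrt\tau\,y)-1,\qquad g(y)=2\one_A(x+\sqrt{\tau+1}\,y)-1 .
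\]
By the choice of $\rho$, we have $Ug(y)=2G_1*\one_A(x+\sqrt\tau\,y)-1$. Hence $f\,Ug=|Ug|\geq g\,Ug$, and
\[
\langle f,Uf\rangle\geq2\langle f,Ug\rangle-\langle g,Ug\rangle\geq\langle g,Ug\rangle.
\]
Two Gaussian points of variance $s$ and correlation $\rho$ have independent midpoint and difference, of variances $s(1+\rho)/2$ and $2s(1-\rho)$. The last inequality therefore says that
\begin{equation}\label{eq:step}
F_x(T_1A;a_\tau,b_\tau)\leq F_x(A;a',b'),\qquad a'=\tfrac{\tau+1}\tau a_\tau,\quad b'=\tfrac{\tau+1}\tau b_\tau .
\end{equation}

Let $a=a_{\tau+1}$ and $b=b_{\tau+1}$. From $\rho_{\tau+1}^2-\rho_\tau^2=\frac1{(\tau+1)(\tau+2)}$ we obtain
\[
a'\leq a\leq(1+\tau^{-2})a',\qquad0\leq b'-b\leq\frac{\sqrt2}{\tau+2}.
\]
The first relation gives $G_{a'}\leq(1+C\tau^{-2})G_a$. By the second, together with Lemma \ref{lem:disc} and \eqref{eq:compare},
\[
\frac{F_x(A;a,b')}{\sqrt{b'}}-\frac{F_x(A;a,b)}{\sqrt b}\leq C(b'-b)\,a^{-1/2}F(A;a,b)\leq C\tau^{-3/2}F(A;a,b).
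\]
Combine these two estimates with \eqref{eq:step}, and use $(\tau+1)/b'=\tau/b_\tau$. This proves \eqref{eq:huisken}.

The errors in \eqref{eq:huisken} are summable, so $\Phi(E^{n-1};\tau)\lesssim\Phi(E;\tau+n-1)$. Since $\tau+n-1\geq n$, inequality \eqref{eq:initial} bounds the right side by $C\Theta(\sqrt n)$.

It suffices to treat $R\geq1$, and we take $\tau=R^2$. The number $2u(1-u)(y)$ is the probability that $E^{n-1}$ separates two independent Gaussian points of mean $y$ and variance $1$. Hence, by \eqref{eq:compare},
\[
R^{-d}\int_{B(x,R)}u(1-u)\lesssim F_x(E^{n-1};\tau+\tfrac12,2)\lesssim F(E^{n-1};a_\tau,b_\tau)\lesssim\frac{\Theta(\sqrt n)}R.\qedhere
\]
\end{proof}

\subsection{From energy to area}
Let $u$ be as in Lemma \ref{lem:density}, and write $\Theta=\Theta(\sqrt n)$. We prove both estimates for the set $Z=\{u=1/2\}$, which contains $\partial E^n$.

For $x\in Z$, let $k(x)$ be the distance from $x$ to $\{|u-1/2|\geq1/4\}$. Since $|\nabla u|\leq1/2$, we have $k(x)\geq1/2$. On $B(x,k(x))$ we have $u(1-u)\geq3/16$, so Lemma \ref{lem:density} gives
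\[
k(x)^d\lesssim\int_{B(x,k(x))}u(1-u)\lesssim\Theta\,k(x)^{d-1}.
\]
Thus $k(x)\leq K:=C\Theta$. Lemma \ref{lem:nodal}, applied to $u-1/2$ with $3k(x)$ in place of $k$, yields
\begin{equation}\label{eq:small}
\Hd(Z\cap B(x,r))\lesssim\max(k(x),r)^2\,r^{d-1},\qquad x\in Z,\ r>0.
\end{equation}
In particular,
\[
\Hd(Z\cap B(x,5k(x)))\lesssim k(x)^{d+1}\lesssim\Theta\int_{B(x,k(x))}u(1-u).
\]
By Vitali's covering lemma, every Borel set $Y$ satisfies
\begin{equation}\label{eq:cover}
\Hd(Z\cap Y)\lesssim\Theta\int_{\{\operatorname{dist}(\cdot,Y)<K\}}u(1-u).
\end{equation}

The triangle inequality and \eqref{eq:energy} give $\int u(1-u)\lesssim P_1(E^{n-1})\leq P(E)$. So \eqref{eq:cover} with $Y=\R^d$ proves \eqref{eq:global}. For $r\geq K$, estimate \eqref{eq:local} follows from \eqref{eq:cover} and Lemma \ref{lem:density}. For $r<K$, it follows from \eqref{eq:small} applied at any point of $Z\cap B(x,r)$ with radius $2r$. \qed

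\section{Proof of Corollary \ref{cor:conv}}

The corollary follows from a statement at fixed time, which holds in every dimension and at every level. Its first assertion is known \cite{EO} and comes out of the same computation.

\begin{lemma}\label{lem:conv}
Let $h_j\to0$, and let $\one_{A_j}\to\one_A$ in $L^1(\R^d)$ with $P(A)<\infty$. Then $\liminf P_{h_j}(A_j)\geq P(A)$.

Suppose moreover that $P_{h_j}(A_j)\to P(A)$. Let $0<\lambda<1$, $u_j=G_{h_j}*\one_{A_j}$ and $Z_j=\{u_j=\lambda\}$. Assume that for every $\eta>0$ there are $K<\infty$ and Borel sets $Z_j'\subset Z_j$ such that, for all $j$,
\begin{equation}\label{eq:hyp}
\Hd(Z_j\setminus Z_j')\leq\eta,\qquad\Hd\big(Z_j\cap B(x,\sqrt{h_j})\big)\leq Kh_j^{(d-1)/2}\quad\text{for }x\in Z_j'.
\end{equation}
Then $\Hd(Z_j)$ and $P(\{u_j>\lambda\})$ both converge to $P(A)$.
\end{lemma}

\begin{proof}
Let $\xi\in C^1_c(\R^d;\R^d)$ with $|\xi|\leq1$. Put $\Delta_j(x,z)=\one_{A_j}(x+\sqrt{h_j}\,z)-\one_{A_j}(x)$ and
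\[
D_j(x)=h_j^{-1/2}\int G_1(z)\,|\Delta_j|\,\Big(1-|\xi(x)|^2\,\one_{\{\Delta_j\,z\cdot\xi(x)>0\}}\Big)\dd z\ \geq\ 0.
\]
With $\zeta(x,z)=|\xi(x)|^2\tanh(Mz\cdot\xi(x))$ and $M>0$, we have
\[
\int D_j\leq\sqrt{2/\pi}\,P_{h_j}(A_j)-h_j^{-1/2}\iint G_1(z)\,\Delta_j\,\zeta\dd x\dd z.
\]
Moving the difference quotient onto $\zeta$, we see that the subtracted term tends to $\iint G_1(z)\zeta(x,z)\,z\cdot\mathrm dD\one_A(x)\dd z$. As $M\to\infty$, this tends to $\sqrt{2/\pi}\int|\xi|\xi\cdot\mathrm dD\one_A$, whose supremum over $\xi$ is $\sqrt{2/\pi}\,P(A)$. The first assertion follows. If $P_{h_j}(A_j)\to P(A)$, it also follows that $\limsup\int D_j$ can be made arbitrarily small by the choice of $\xi$.

Fix $\eta\in(0,1)$. We claim that there are $R\geq1$ and $\beta>0$, independent of $\xi$, with the following property. If $j$ is large, $x\in Z_j$ and
\begin{equation}\label{eq:good}
\int_{B(x,R\sqrt{h_j})}D_j<\beta h_j^{(d-1)/2},
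\end{equation}
then $\nabla u_j(x)\neq0$ and $\xi(x)\cdot\nabla u_j(x)\geq(1-\eta)|\nabla u_j(x)|$.

Suppose not. Take $R\to\infty$ and $\beta\to0$, and rescale the counterexamples by $\sqrt{h_j}$ about $x$, with $j$ so large that $\xi$ is nearly constant on the ball. We obtain sets $W_i$ with $G_1*\one_{W_i}(0)=\lambda$, and vector fields converging locally uniformly to a constant $\xi_0$, for which the rescaled integrand of $D_j$ tends to zero in $L^1_{\rm loc}$. Write $\Delta_i=\one_{W_i}(y+z)-\one_{W_i}(y)$. If $|\xi_0|=1$, set $e=\xi_0$. If $|\xi_0|<1$, then $\Delta_i\to0$ in $L^1_{\rm loc}$, and we let $e$ be any unit vector. In both cases $\Delta_i^-\to0$ in $L^1_{\rm loc}$ on $\{z\cdot e>0\}$.

For $0\leq\chi\in C_c^1$ we have
\[
\int\chi|\Delta_i|\dd y\leq\|\nabla\chi\|_1|z|+2\int\chi\Delta_i^-\dd y .
\]
Average this over the half-ball $\{|z|<\varepsilon,\ z\cdot e>0\}$. It shows that $\one_{W_i}$ is asymptotically within $O(\varepsilon)$, in $L^1_{\rm loc}$, of its averages over half-balls, which are uniformly Lipschitz. Hence a subsequence converges in $L^1_{\rm loc}$ to some $\one_W$. This limit is nondecreasing in every direction $z$ with $z\cdot e>0$, and $G_1*\one_W(0)=\lambda$. So $W$ is a half-space with inner normal $e$, which rules out $|\xi_0|<1$. Therefore $\nabla G_1*\one_{W_i}(0)$ tends to a positive multiple of the unit vector $\xi_0$. This contradiction proves the claim.

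Let $Z_j''$ be the set of points of $Z_j'$ that satisfy \eqref{eq:good}. Using a maximal $\sqrt{h_j}$-separated subset of $Z_j'\setminus Z_j''$ and \eqref{eq:hyp}, we get
\[
\Hd(Z_j'\setminus Z_j'')\lesssim KR^d\beta^{-1}\int D_j.
\]
We choose $\xi$ so that the left side is at most $\eta$ for large $j$.

The set $V_j=\{u_j>\lambda\}$ is bounded, and its perimeter measure is dominated by the finite measure $\Hd|_{Z_j}$. Near each point of $Z_j''$ its boundary is smooth, coincides with $Z_j$, and has inner normal $\nabla u_j/|\nabla u_j|$. Hence
\[
(1-\eta)\Hd(Z_j'')\leq\int\xi\cdot\mathrm dD\one_{V_j}+2\eta.
\]
Since $\one_{V_j}\to\one_A$ in $L^1$, the integral tends to $\int\xi\cdot\mathrm dD\one_A\leq P(A)$. Letting $\eta\to0$ gives $\limsup\Hd(Z_j)\leq P(A)$. On the other hand, $P(A)\leq\liminf P(V_j)$ and $P(V_j)\leq\Hd(Z_j)$.
\end{proof}

We now prove the corollary. It is enough to do so along a subsequence of any given subsequence. Set $A_j(t)=E_{h_j}(t-h_j)$, so that $E_{h_j}(t)=T_{h_j}A_j(t)$. By continuity of translations, we may assume that both $A_j(t)$ and $E_{h_j}(t)$ converge to $E(t)$ in $L^1$ for almost every $t$. By Theorem \ref{thm:main}, $P(E(t))$ is essentially bounded.

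If \eqref{eq:LS} holds, then \eqref{eq:LO} follows from $P_h\leq P$, the first assertion of Lemma \ref{lem:conv} and Fatou's lemma.

Conversely, assume \eqref{eq:LO}. By \eqref{eq:energy}, it also holds with $A_j(t)$ in place of $E_{h_j}(t)$. Together with the first assertion of Lemma \ref{lem:conv}, this gives $P_{h_j}(A_j(t))\to P(E(t))$ in $L^1(0,t_0)$, and so almost everywhere along a subsequence. We proved \eqref{eq:local} for the whole level set, so \eqref{eq:hyp} holds with $\lambda=1/2$ and $Z_j'=Z_j$. The quantity $\Hd(\partial E_{h_j}(t))$ lies between the two quantities in the conclusion of Lemma \ref{lem:conv}, and thus tends to $P(E(t))$ for almost every $t$. Dominated convergence, justified by \eqref{eq:global}, yields \eqref{eq:LS}. \qed

\section{Remarks}

\subsection{The hypotheses}
The restriction $d\leq3$ enters only through Lemma \ref{lem:disc}. Theorem \ref{thm:main} and Corollary \ref{cor:conv} hold in any dimension in which that lemma does, but we do not prove it for $d\geq4$. We also do not know whether the factor $\Theta$ in \eqref{eq:global} can be removed. For $n=1$ it can, by Theorem \ref{thm:one} below.

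\subsection{The perimeter is not monotone}\label{sec:sharp}
Let $A\subset\R^2$ be the union of the discs of radius $\sqrt{2\pi}$ centered at the points of $2\pi\mathbb Z^2$. It has area fraction $1/2$. By Fourier expansion,
\[
G_h*\one_A=\tfrac12+c\,e^{-h/2}(\cos x_1+\cos x_2)+O(e^{-h}),
\]
where $c$ is a positive multiple of the Bessel value $J_1(\sqrt{2\pi})>0$. As $h\to\infty$, the set $T_hA$ converges in the cell $(-\pi,\pi)^2$ to the square $\{|x_1|+|x_2|<\pi\}$. The ratio of the perimeters of the square and the disc is $2/\sqrt\pi>1.12$.

Fix a large $h$, and let $E$ consist of a large square block of the discs. In the cells far from the edge of the block, $T_hE$ is close to $T_hA$ in $L^1$. Lower semicontinuity of the perimeter then gives $P(T_hE)>1.1\,P(E)$. So thresholding, unlike mean curvature flow, can increase length.

\subsection{A single step in any dimension}\label{sec:one}
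A set of finite perimeter is classically approximated by superlevel sets of its mollifications, at almost every level and along a subsequence \cite[Theorem 13.8]{Maggi}. For a prescribed level of the heat flow, Talipov \cite[Section 4]{Talipov} recently obtained area bounds by analyticity and compactness, for sets satisfying a uniform upper density bound. In $\R^d$ no such assumption is needed.

\begin{theorem}\label{thm:one}
Let $d\geq2$ and $0<\lambda<1$. There is $C=C(d,\lambda)$ such that, for every set $E$ of finite measure and finite perimeter and every $h>0$,
\[
\Hd(\{G_h*\one_E=\lambda\})\leq C\,P(E).
\]
Moreover, $\Hd(\{G_h*\one_E=\lambda\})$ and $P(\{G_h*\one_E>\lambda\})$ tend to $P(E)$ as $h\to0$.
\end{theorem}

\begin{proof}
Take first $h=1$. Put $\delta=\min(\lambda,1-\lambda)$, $u_s=G_s*\one_E$, $Z=\{u_1=\lambda\}$ and $\mu=G_2*|D\one_E|$. The function $\mu$ is bounded and continuous, and $\int\mu=P(E)$.

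We bound $u_1-\lambda$ from below by logarithmic convexity, in the spirit of \cite{Poon}. For $y\in\R^d$ and $0\leq s\leq1$, let
\[
S(s)=\int(u_s-\lambda)^2\,G_{2-s}(\cdot-y)=\sum_{j\geq0}c_j\,(1-s/2)^j .
\]
Here $c_j\geq0$ is the squared norm of the Hermite component of degree $j$ of $\one_E-\lambda$, with respect to $G_2(\cdot-y)$. Clearly $S(0)\geq\delta^2$.

We use Ledoux's inequality \cite{Ledoux}: two Gaussian points of mean $y$, variance $2$ and correlation $\cos\theta$, $0\leq\theta\leq\pi/2$, are separated by $E$ with probability at most $2\theta\mu(y)/\sqrt\pi$. With $\cos\theta=1-s/2$, it gives
\begin{equation}\label{eq:ledoux}
S(0)-S(s)=\int u_s(1-u_s)\,G_{2-s}(\cdot-y)\leq\sqrt s\,\mu(y).
\end{equation}
Choose $s=\delta^4/(4(1+\mu(y))^2)$, so that $S(s)\geq S(0)/2$. Define $q\in[1,2/s]$ by $(1-s/2)^q=1/2$. By Jensen's inequality,
\[
S(1)\geq S(0)\big(S(s)/S(0)\big)^q\geq e^{-C(1+\mu(y))^2}.
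\]
Since $|u_1-\lambda|\leq1$ and $G_1$ has Gaussian tails, we conclude that
\begin{equation}\label{eq:lower}
\max_{\overline B(y,k)}|u_1-\lambda|\geq e^{-k^2},\qquad k=C'(1+\mu(y)).
\end{equation}

For $x\in Z$, let $r(x)$ be the least $r\geq1$ such that $\min_{\overline B(x,r)}\mu\leq r$. These radii are bounded. By \eqref{eq:lower} and Lemma \ref{lem:nodal},
\begin{equation}\label{eq:onelocal}
\Hd(Z\cap B(x,r))\lesssim\max(r(x),r)^2\,r^{d-1},\qquad r>0 .
\end{equation}
If $r(x)>1$, then $\mu\geq r(x)$ on $B(x,r(x))$ by minimality. If $r(x)=1$, then $\mu\gtrsim1$ on $B(x,1)$; this follows from \eqref{eq:ledoux} with $s=1$, because $u_1(1-u_1)\geq\delta/4$ on $B(x,\delta)$. In either case,
\[
\Hd(Z\cap B(x,5r(x)))\lesssim r(x)^{d+1}\lesssim\int_{B(x,r(x))}\mu .
\]
Vitali's covering lemma gives $\Hd(Z)\lesssim P(E)$, and the first assertion follows by scaling.

For the limit we apply Lemma \ref{lem:conv} with $A_j=E$. Its first assertion and $P_h\leq P$ give $P_h(E)\to P(E)$, so it remains to check \eqref{eq:hyp}. Given $K\geq1$, let $Z'$ be the part of the level set where, after rescaling, $r(x)\leq K$. On $Z'$ we have the local bound by \eqref{eq:onelocal}. With $\sigma=|D\one_E|$, the covering argument shows that the rest of the level set has measure at most
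\[
C\int_{\{\sqrt h\,G_{2h}*\sigma>K\}}G_{2h}*\sigma .
\]
Let $\sigma_N$ be the restriction of $\sigma$ to the points $x$ with $\sigma(B(x,r))\leq Nr^{d-1}$ for all $r>0$. By De Giorgi's structure theorem, $(\sigma-\sigma_N)(\R^d)\to0$ as $N\to\infty$. Also $\sqrt h\,G_{2h}*\sigma_N\leq C_0N$ for all $h$, with $C_0=C_0(d)\geq1$. For $K=2C_0N$, the last integral is therefore at most $2(\sigma-\sigma_N)(\R^d)$, uniformly in $h$. This proves \eqref{eq:hyp}.
\end{proof}

The median filter with Gaussian weights acts on a function by applying $T_h$ to each of its superlevel sets \cite{EGL}; see also \cite{KL}. By Theorem \ref{thm:one} and the coarea formula, it multiplies the total variation of a nonnegative function in $BV(\R^d)$ by at most a dimensional constant.

\end{document}
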